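\documentclass[12pt,a4paper,twoside]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\mean}[1]{\left\langle #1 \right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Long-time statistics of the defocusing NLS equation]{Gaussian bounds for the long-time statistics of the defocusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

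\begin{document}

\begin{abstract}
We study the values taken over long times by solutions of the defocusing cubic Schr\"odinger equation on a circle of arbitrary length. Experiments and simulations indicate that large intensities are rarer than the Rayleigh law of linear theory predicts. We prove this by establishing a Lee--Yang theorem for the one-point distribution on every invariant torus, together with a sharp inequality for its fourth moment. It follows that the time average of $|\psi|^{2k}$ is at most $k!\,m^k(1-\delta)^{k-1}$, where $m$ is the mean intensity and $\delta>0$ is an explicit function of mass, momentum and energy. For $k=2$, the bound holds for the space-time average of every solution of finite energy. For $k\ge3$, it holds for non-resonant solutions, in particular for almost all Gaussian initial data, and it can fail for resonant ones. Applications include a bound for the frequency of rogue waves and a nonlinear Paley--Zygmund theorem. Earlier work on this phenomenon was numerical, perturbative or formal, or concerned special families of solutions.
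\end{abstract}

\maketitle

\section{Introduction}

A superposition of many linear waves with random phases is approximately Gaussian. Its intensity $|\psi|^2$ then follows the \emph{Rayleigh law}: if the mean intensity is $m$, the $k$-th moment is $k!\,m^k$, and the level $rm$ is exceeded with probability $e^{-r}$. A basic question in the theory of integrable turbulence, initiated by Zakharov~\cite{Za}, is how this law is changed by a nonlinear integrable evolution. In this paper, the evolution is given by the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{eq:nls}
i\psi_t=-\psi_{xx}+2|\psi|^2\psi,\qquad x\in\R/\ell\Z .
\end{equation}

Randoux, Walczak, Onorato and Suret~\cite{RWOS1,RWOS2} found, both numerically and in optical fibres, that Gaussian initial data for \eqref{eq:nls} relax to a state whose tails lie \emph{below} the Rayleigh law. (For the focusing equation they lie above it.) They point out that there is no systematic theory of this distribution, and the determination of such distributions is listed as an open question in the survey~\cite{Su}.

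Several partial explanations have been given. Janssen~\cite{Ja} computed the fourth moment in a weakly nonlinear approximation, and Roberti et al.~\cite{RERS} obtained its short-time expansion for small dispersion. Del Vecchio Del Vecchio et al.~\cite{DV} derived formulas for the intensity distribution by a formal semiclassical limit of the quantum Bose gas. Tovbis and Wang~\cite{TW} computed the fourth moment for dark soliton condensates of genus zero and one. For the focusing equation, see \cite{CERTRS,CE}. We know of no earlier proof that the long-time moments of general solutions of \eqref{eq:nls} stay below their Rayleigh values, even for the fourth moment.

We prove that they do, with an explicit margin. Write $\mean{\cdot}$ for the mean over the circle, and consider the conserved quantities
\begin{equation}\label{eq:conserved}
m=\mean{|\psi|^2},\qquad p=\mean{\Im\bar\psi\psi_x},\qquad H=\mean{|\psi_x|^2+|\psi|^4},\qquad
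\delta=\frac{m^2}{2(H-p^2/m)} .
\end{equation}
For $\psi\ne0$, the Cauchy--Schwarz inequality gives $0<\delta\le\frac12$. Our final result (Theorem~\ref{thm:time}) is the inequality
\begin{equation}\label{eq:main}
\lim_{T\to\infty}\frac1T\int_0^T\mean{|\psi(\cdot,t)|^{2k}}dt\ \le\ k!\,m^k(1-\delta)^{k-1}.
\end{equation}
For $k=2$ it holds for all non-zero initial data in $H^1$, with equality for plane waves. For $k\ge3$ it holds outside a set of resonant data, which is meagre and is null for every non-degenerate Gaussian measure. No smallness is assumed, and the length $\ell$ does not appear in the bound. All our dynamical statements concern time averages on a circle. We do not prove convergence of the distribution at fixed large times, nor do we treat the whole line.

For the linear equation, the bound $2m^2$ for $k=2$ goes back to Zygmund~\cite{Zy}. For $k=3$, Bourgain~\cite{Bo} showed that no constant multiple of $m^3$ is a bound. Thus \eqref{eq:main} is a nonlinear effect. Bourgain's example will also show that the resonant data have to be excluded.

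The proof runs as follows. Each solution moves on an invariant torus, and we study the value of a random element of this torus at one point. For a finite-gap torus, the Laplace transform of its real part is a multiple integral with a Vandermonde factor, and therefore a determinant. The size of this determinant grows with the number of excited modes, so that we cannot expect to evaluate it. Instead, we show that each of its zeros is an eigenvalue of a problem for the Hilbert transform, and is therefore purely imaginary. This is the Lee--Yang property (Theorem~\ref{thm:leeyang}). The passage from this property to moment inequalities follows Newman~\cite{Ne} and Havrilla, Nayar and Tkocz~\cite{HNT}. The margin $\delta$ comes from a variational estimate for the same problem (Theorem~\ref{thm:fourth}).

Section~\ref{sec:tori} recalls the normal form of \eqref{eq:nls} and defines the one-point distribution. In Section~\ref{sec:finite} we derive the determinant formula, and in Section~\ref{sec:det} we locate the zeros of the determinant. The two theorems on invariant tori are proved in Sections~\ref{sec:moments} and~\ref{sec:fourth}, and Section~\ref{sec:time} transfers them to time averages. Section~\ref{sec:applications} contains applications and examples showing that the results are sharp.

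\section{Invariant tori}\label{sec:tori}

In this section we state the known facts about \eqref{eq:nls} on which we rely, and we introduce the random variable that is studied in the rest of the paper.

The map $\psi(x,t)\mapsto\ell\psi(\ell x,\ell^2t)$ sends solutions of period $\ell$ to solutions of period $1$. It leaves $\delta$ and the ratios $\mean{|\psi|^{2k}}/m^k$ unchanged. We therefore take $\ell=1$ until Section~\ref{sec:applications}. We write $\T=\R/\Z$, and $L^2$, $H^s$ for the usual spaces of complex functions on $\T$.

For $\varphi\in L^2$, let $Y(\lambda)$ be the monodromy matrix over $[0,1]$ of the Zakharov--Shabat system
\begin{equation}\label{eq:zs}
f_1'=-i\lambda f_1+i\varphi f_2,\qquad f_2'=i\lambda f_2-i\bar\varphi f_1 .
\end{equation}
Put $\Delta(\lambda)=\operatorname{tr}Y(\lambda)$ and $\chi(\lambda)=(1,-1)\,Y(\lambda)\,(1,1)^{\mathsf T}$. With $\pi_0=1$ and $\pi_n=\pi n$ for $n\neq0$, we have (see \cite{GK})
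\begin{equation}\label{eq:products}
\Delta(\lambda)^2-4=-4\prod_{n\in\Z}\frac{(\lambda_n^+-\lambda)(\lambda_n^--\lambda)}{\pi_n^2},
\qquad
\chi(\lambda)=2i\prod_{n\in\Z}\frac{\mu_n-\lambda}{\pi_n}.
\end{equation}
All these zeros are real, and $\lambda_{n-1}^+<\lambda_n^-\le\mu_n\le\lambda_n^+$. The numbers $\lambda_n^\pm$ form the \emph{periodic spectrum}, and the $\mu_n$ are the \emph{Dirichlet eigenvalues}. The \emph{gap} $[\lambda_n^-,\lambda_n^+]$ is called \emph{open} if it is not a point.

Suppose that $\varphi\ne0$ is a \emph{finite-gap} potential, that is, only finitely many gaps are open. We then renumber the open gaps from left to right as $G_1,\dots,G_N$, and denote their union by $G$. The midpoint of $G_j$ is $\tau_j$, and the Dirichlet eigenvalue in $G_j$ is $\mu_j$. Let $R$ be the monic polynomial of degree $2N$ that vanishes at the end points of the $G_j$. Then
\[
\Gamma_j=\{(\lambda,w)\in G_j\times\R\ :\ w^2=-R(\lambda)\}
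\]
is a circle, on which $d\lambda/w$ is a smooth form without zeros.

The following proposition collects results from the book of Gr\'ebert and Kappeler~\cite{GK}; see also McKean and Vaninsky~\cite{MV}. For the expansion in (iii), see also \cite{KP,Ko}.

\begin{proposition}[Birkhoff coordinates]\label{prop:birkhoff}
There is a real analytic diffeomorphism $\Phi:L^2\to\ell^2(\Z)$, $\varphi\mapsto(z_n)$, with the following properties.
\begin{enumerate}
\item[(i)] It is symplectic for the forms $2\Im\mean{\bar u w}$ and $2\Im\sum\bar u_nw_n$. For each integer $s\ge1$, it restricts to a real analytic diffeomorphism from $H^s$ onto the space of sequences with $\sum(1+n^2)^s|z_n|^2<\infty$. Moreover, $\Phi(0)=0$ and $d\Phi(0)\varphi=(-\hat\varphi(-n))_{n\in\Z}$.
\item[(ii)] Two potentials have the same periodic spectrum if and only if they have the same \emph{actions} $I_n=|z_n|^2$. The $n$-th gap is open if and only if $I_n>0$. We have $m=\sum I_n$.
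\item[(iii)] On $H^1$, the quantities $p$ and $H$ are real analytic functions of the actions. Equation~\eqref{eq:nls} becomes $z_n(t)=e^{-i\omega_nt}z_n(0)$, where the \emph{frequencies} $\omega_n=\partial H/\partial I_n$ are real analytic. At $I=0$ we have $\omega_n=(2\pi n)^2$, $\partial\omega_n/\partial I_n=2$, and $\partial\omega_n/\partial I_j=4$ for $j\ne n$.
\item[(iv)] For a finite-gap potential, each $\mu_j$ has a distinguished lift $\mu_j^*\in\Gamma_j$. Up to sign, the arguments of the $N$ non-zero coordinates are
\[
\theta_k=\sum_{j=1}^N\int_{\lambda_j^-}^{\mu_j^*}\frac{Q_k(\lambda)\,d\lambda}{w}\pmod{2\pi},\qquad 1\le k\le N .
\]
Here $\lambda_j^-$ is the left end point of $G_j$. The $Q_k$ are the real polynomials of degree less than $N$ for which the integral of $Q_k\,d\lambda/w$ over the suitably oriented circle $\Gamma_j$ is $2\pi$ if $j=k$, and $0$ otherwise.
\end{enumerate}
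\end{proposition}

By (i) and (ii), finite-gap potentials are smooth. The compact group $\Theta=(\R/2\pi\Z)^\Z$ acts continuously on $L^2$, and on $H^1$, by
\[
\theta\cdot\varphi=\Phi^{-1}\big((e^{i\theta_n}z_n)_{n\in\Z}\big).
\]
The orbit of $\varphi$ is its \emph{invariant torus}. It carries a unique $\Theta$-invariant probability measure, which we call the \emph{torus measure}.

\begin{definition}
For $\varphi\in L^2$, let $W=(\theta\cdot\varphi)(x)$, where $(\theta,x)$ is distributed according to Haar measure on $\Theta\times\T$. The law of $W$ is the \emph{one-point distribution} of $\varphi$. Its moments are denoted by
\[
M_k=M_k(\varphi)=\E|W|^{2k}\in[0,\infty].
\]
In particular, $M_0=1$ and $M_1=m$.
\end{definition}

\begin{lemma}\label{lem:invariance}
The torus measure is invariant under translations and under multiplication by constants of modulus one. Hence $W$ is rotation invariant, and, if $\varphi\in H^1$, then $(\theta\cdot\varphi)(x)$ has the law of $W$ for each fixed $x$.
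\end{lemma}

\begin{proof}
Both maps are symplectic and preserve the periodic spectrum, hence the actions. They therefore commute with the Hamiltonian flows of the actions, which are the rotations of single coordinates $z_n$. These rotations generate a dense subgroup of $\Theta$. Thus both maps send the torus to itself and commute with $\Theta$, and so they preserve the torus measure.
\end{proof}

\begin{lemma}\label{lem:truncation}
Let $\varphi_n$ be obtained from $\varphi$ by setting $z_j=0$ for $|j|>n$, and let $W_n=(\theta\cdot\varphi_n)(x)$. Then $W_n\to W$ in $L^2(\Theta\times\T)$. If $\varphi\in H^1$, then $\varphi_n\to\varphi$ in $H^1$, and $W_n\to W$ uniformly.
\end{lemma}

\begin{proof}
The rotations of $\Phi(\varphi)$ and of all its truncations form a compact set in the sequence space, on which $\Phi^{-1}$ is uniformly continuous. Hence $\theta\cdot\varphi_n\to\theta\cdot\varphi$ uniformly in $\theta$, in $L^2$ or in $H^1$, respectively.
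\end{proof}

We shall use the generating functions
\[
Z(\alpha)=\E\,e^{\alpha\Re W},\qquad F(s)=\sum_{k\ge0}\frac{M_k}{k!^2}\,s^k .
\]
Rotation invariance gives $\E(\Re W)^{2k}=4^{-k}\binom{2k}{k}M_k$, and the odd moments vanish. Consequently, whenever $F$ is entire,
\begin{equation}\label{eq:ZF}
Z(\alpha)=F(\alpha^2/4).
\end{equation}

\section{Finite-gap tori}\label{sec:finite}

Our aim here is an exact formula for $Z(\alpha)$ (Corollary~\ref{cor:det}). Throughout this section and the next, $\varphi\neq0$ is a finite-gap potential, and $\E$ denotes the average over its torus. The ingredients are classical. Averaging over a torus by means of Dirichlet eigenvalues goes back at least to Flaschka, Forest and McLaughlin~\cite{FFM}, and for the trace formula \eqref{eq:trace} see \cite{GG,GK}. We include proofs in order to fix the normalisations.

\begin{lemma}\label{lem:law}
Under the torus measure, the density of $(\mu_1,\dots,\mu_N)$ on $G_1\times\dots\times G_N$ is proportional to
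\[
\prod_{1\le i<j\le N}(\mu_j-\mu_i)\prod_{j=1}^N|R(\mu_j)|^{-1/2}.
\]
\end{lemma}

\begin{proof}
The formula in Proposition~\ref{prop:birkhoff}(iv) defines a smooth map from $\Gamma_1\times\dots\times\Gamma_N$ to $(\R/2\pi\Z)^N$. Its Jacobian with respect to the forms $d\mu_j/w_j$ is $\det(Q_k(\mu_j))$. The $Q_k$ are a basis of the polynomials of degree less than $N$, so this is a non-zero multiple of the Vandermonde determinant. It does not vanish, since the gaps are disjoint. Thus the map is a covering. By the normalisation of the $Q_k$, it induces an isomorphism of fundamental groups, and so it is a diffeomorphism. The law of $(\mu_1^*,\dots,\mu_N^*)$ is the pull-back of Haar measure, which gives the claim.
\end{proof}

Let $U(\lambda)=\prod_{j=1}^N(\lambda-\mu_j)$. Let $y(\lambda)$ be the branch of $\sqrt{R(\lambda)}$ on $\C\setminus G$ with $y\sim\lambda^N$ at infinity.

\begin{lemma}\label{lem:trace}
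Every potential $\psi$ on the torus satisfies
\begin{equation}\label{eq:trace}
\Re\psi(0)=\sum_{j=1}^N(\mu_j-\tau_j).
\end{equation}
Furthermore, as $\lambda\to\infty$,
\begin{equation}\label{eq:EU}
\frac{\E\,U(\lambda)}{y(\lambda)}=1+\frac{m}{2\lambda^2}-\frac{p}{2\lambda^3}+\frac{3H}{8\lambda^4}+O(\lambda^{-5}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda\to i\infty$. The two Floquet solutions of \eqref{eq:zs} with potential $\psi$ are proportional to $(1,r)$ and $(s,1)$, where $r$ and $s$ are the small periodic solutions of the Riccati equations
\[
2\lambda r=\bar\psi+\psi r^2-ir',\qquad 2\lambda s=\psi+\bar\psi s^2+is' .
\]
With $\zeta=1/(2\lambda)$, they have the standard asymptotic expansions
\[
r=\zeta\bar\psi-i\zeta^2\bar\psi'+\zeta^3(\psi\bar\psi^2-\bar\psi'')+\cdots,\qquad
s=\zeta\psi+i\zeta^2\psi'+\zeta^3(\bar\psi\psi^2-\psi'')+\cdots.
\]
Let $\xi$ and $\xi^{-1}$ be the corresponding multipliers. Expanding $(1,1)$ in the two eigenvectors of $Y(\lambda)$, we find
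\[
\chi=(\xi-\xi^{-1})\frac{(1-r)(1-s)}{1-rs},
\]
where $r$ and $s$ are taken at $x=0$. Now $(\xi-\xi^{-1})^2=\Delta^2-4$. In \eqref{eq:products} the closed gaps cancel, so that $\chi^2/(\Delta^2-4)=U^2/R$. Comparing limits at infinity to fix the sign, we obtain
\begin{equation}\label{eq:Uy}
\frac{U}{y}=\frac{1+rs}{1-rs}-\frac{r+s}{1-rs}.
\end{equation}
The coefficient of $\lambda^{-1}$ is $-\sum(\mu_j-\tau_j)$ on the left and $-\Re\psi(0)$ on the right. This proves \eqref{eq:trace}.

Next, we average the coefficients in \eqref{eq:Uy} using Lemma~\ref{lem:invariance}. The second term is odd under $\psi\mapsto-\psi$ and contributes nothing. In the first term, we may replace the value at $0$ by the mean over $x$. Since
\begin{align*}
\mean{rs}&=m\zeta^2-2p\zeta^3+\mean{3|\psi'|^2+2|\psi|^4}\zeta^4+O(\zeta^5),\\
\mean{(rs)^2}&=\mean{|\psi|^4}\zeta^4+O(\zeta^5),
\end{align*}
this mean is $1+2m\zeta^2-4p\zeta^3+6H\zeta^4+O(\zeta^5)$, which is \eqref{eq:EU}.
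\end{proof}

\begin{corollary}\label{cor:det}
For $\alpha\in\C$ we have $Z(\alpha)=e^{-\alpha(\tau_1+\dots+\tau_N)}D(\alpha)/D(0)$, where
\[
D(\alpha)=\det_{1\le j,k\le N}\left(\int_{G_j}\frac{e^{\alpha\lambda}\lambda^{k-1}}{\sqrt{|R(\lambda)|}}\,d\lambda\right).
\]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:invariance} and \eqref{eq:trace}, the variable $\Re W$ has the law of $\sum(\mu_j-\tau_j)$. Write the product of differences in Lemma~\ref{lem:law} as $\det(\mu_j^{k-1})$, and integrate the $j$-th row over $G_j$.
\end{proof}

\section{Determinants and the Hilbert transform}\label{sec:det}

The determinant $D(\alpha)$ vanishes exactly when some polynomial satisfies $N$ linear conditions. We now turn these conditions into a singular integral equation on $G$, in which the number of gaps no longer plays a role.

The Hilbert transform
\[
\Hil g(\lambda)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{g(s)}{\lambda-s}\,ds
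\]
is the Fourier multiplier $-i\operatorname{sgn}\xi$. It is skew-adjoint on $L^2(\R)$, bounded on $L^{3/2}(\R)$, and it commutes with differentiation. Let $\mathcal V$ be the space of functions in $W^{1,3/2}(\R)$ that vanish outside $G$. For $\rho,\sigma\in\mathcal V$, we put
\[
B(\rho,\sigma)=\int_\R\bar\sigma\,\Hil(\rho')\,d\lambda=\frac1{2\pi}\int_\R|\xi|\,\hat\rho(\xi)\overline{\hat\sigma(\xi)}\,d\xi .
\]
The second equality holds for smooth functions and extends by density, because $W^{1,3/2}(\R)$ embeds in $H^{1/2}(\R)$ and in $L^\infty(\R)$. Thus $B$ is a positive definite Hermitian form on $\mathcal V$.

\begin{lemma}\label{lem:hilbert}
Let $\alpha\in\C$. Let $Q$ be a polynomial of degree at most $N$, with coefficient $c$ at $\lambda^N$, such that
\begin{equation}\label{eq:periods}
\int_{G_j}\frac{e^{\alpha\lambda}Q(\lambda)}{\sqrt{|R(\lambda)|}}\,d\lambda=0,\qquad j=1,\dots,N.
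\end{equation}
Define $g=(-1)^{N-j+1}Q/\sqrt{|R|}$ on $G_j$ and $g=0$ outside $G$, and put
\[
\rho(\lambda)=e^{-\alpha\lambda}\int_{-\infty}^\lambda e^{\alpha s}g(s)\,ds .
\]
Then $\rho\in\mathcal V$ and $\rho'+\alpha\rho=g$. Moreover,
\begin{equation}\label{eq:cauchy}
\frac{Q(\lambda)}{y(\lambda)}=c-\frac1\pi\int_G\frac{\rho'(s)+\alpha\rho(s)}{\lambda-s}\,ds,\qquad\lambda\in\C\setminus G,
\end{equation}
and
\begin{equation}\label{eq:sie}
\Hil(\rho')+\alpha\Hil\rho=c\qquad\text{almost everywhere on }G.
\end{equation}
\end{lemma}

\begin{proof}
The function $g$ has at worst inverse square root singularities, and so it lies in $L^{3/2}(\R)$. By \eqref{eq:periods}, the function $\rho$ vanishes outside $G$. This gives the first two claims.

On $G_j$, the boundary values of $y$ from above and from below are $\pm i(-1)^{N-j}\sqrt{|R|}$. Hence those of $Q/y$ are $\pm ig$. Since $Q/y\to c$ at infinity, Cauchy's formula gives \eqref{eq:cauchy}. By the Plemelj formula, the mean of the two boundary values of the right hand side of \eqref{eq:cauchy} is $c-\Hil g$. On the left hand side, this mean is zero.
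\end{proof}

\begin{lemma}\label{lem:zeros}
Every zero of $D$ is purely imaginary.
\end{lemma}

\begin{proof}
If $D(\alpha)=0$, then some non-zero polynomial $Q$ of degree less than $N$ satisfies \eqref{eq:periods}. Lemma~\ref{lem:hilbert} applies with $c=0$, and $\rho\neq0$. We multiply \eqref{eq:sie} by $\bar\rho$, which vanishes outside $G$, and integrate:
\[
B(\rho,\rho)+\alpha\int_\R\bar\rho\,\Hil\rho\,d\lambda=0 .
\]
The first term is positive. The integral is purely imaginary, since $\Hil$ is skew-adjoint. Hence $\alpha$ is purely imaginary.
\end{proof}

\begin{example}
A constant potential $A>0$ has the single gap $[-A,A]$. Here $Z(\alpha)=J_0(iA\alpha)$, and Lemma~\ref{lem:zeros} says that the Bessel function $J_0$ has only real zeros.
\end{example}

\section{Moments of arbitrary order}\label{sec:moments}

We are ready for the first main result. It applies to every invariant torus in $L^2$.

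\begin{theorem}\label{thm:leeyang}
Let $\varphi\in L^2\setminus\{0\}$. Then $F$ is entire, and all its zeros are real and negative. Equivalently, the characteristic function of $\Re W$ is entire and has only real zeros. The sequence $M_k/k!$ is log-concave, and
\begin{equation}\label{eq:moments}
M_k\ \le\ k!\,m^k\left(\frac{M_2}{2m^2}\right)^{k-1}\le\ k!\,m^k,\qquad k\ge1 .
\end{equation}
\end{theorem}

\begin{proof}
First, let $\varphi$ be a finite-gap potential. Then $W$ is bounded, so that $F$ is entire of order at most $\frac12$. By \eqref{eq:ZF}, Corollary~\ref{cor:det} and Lemma~\ref{lem:zeros}, its zeros are negative. Hadamard's theorem gives
\[
F(s)=\prod_j(1+\kappa_js),\qquad\kappa_j>0,\qquad\sum_j\kappa_j=m .
\]
Thus $M_k=k!^2e_k$, where $e_k$ is the $k$-th elementary symmetric function of the $\kappa_j$. Newton's inequalities imply $k\,e_k^2\ge(k+1)\,e_{k-1}e_{k+1}$, first for finitely many variables and then in the limit. This says that $b_k=M_k/k!=k!\,e_k$ is log-concave. The ratios $b_{k+1}/b_k$ are therefore non-increasing. The first two of them are $m$ and $M_2/(2m)$, and \eqref{eq:moments} follows.

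For general $\varphi$, we use the truncations of Lemma~\ref{lem:truncation}. They satisfy $M_k(\varphi_n)\le k!\,m^k$ for all $k$. Hence each power $|W_n|^{2k}$ is uniformly integrable in $n$, and $M_k(\varphi_n)\to M_k(\varphi)$. The inequalities pass to the limit. The same bound shows that the functions $F$ belonging to $\varphi_n$ converge locally uniformly to that of $\varphi$. Since $F(0)=1$, Hurwitz's theorem gives the statement on the zeros.
\end{proof}

\section{The fourth moment}\label{sec:fourth}

By \eqref{eq:moments}, any improvement of the bound $M_2\le2m^2$ improves all higher moments by an exponential factor. In this section we obtain such an improvement by applying Lemma~\ref{lem:hilbert} to polynomials of degree exactly $N$. In the two lemmas below, $\varphi\neq0$ is again a finite-gap potential.

For real $\alpha$, consider the monic polynomial
\[
U_\alpha(\lambda)=\frac{\E\big[e^{\alpha X}U(\lambda)\big]}{Z(\alpha)},\qquad X=\sum_{j=1}^N(\mu_j-\tau_j).
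\]
It satisfies \eqref{eq:periods}, by the argument that proves Heine's formula for orthogonal polynomials. Indeed, by Lemma~\ref{lem:law}, the $j$-th integral in \eqref{eq:periods} is an integral over $(\lambda,\mu_1,\dots,\mu_N)$ whose integrand changes sign when $\lambda$ and $\mu_j$ are exchanged, and both variables range over $G_j$.

Let $\rho_\alpha\in\mathcal V$ be the real function that Lemma~\ref{lem:hilbert} associates with $U_\alpha$, and put $v=\rho_0$. The explicit formula for $\rho_\alpha$ shows that $\rho_\alpha\to v$ uniformly as $\alpha\to0$. Since $U/y=1-X/\lambda+O(\lambda^{-2})$, the coefficient of $\lambda^{-1}$ in \eqref{eq:cauchy} gives
\begin{equation}\label{eq:logder}
\frac{Z'(\alpha)}{Z(\alpha)}=\frac\alpha\pi\int\rho_\alpha .
\end{equation}
Here and below, integrals without limits are taken over $\R$ with respect to $d\lambda$. The function $v$ is the imaginary part of the quasi-momentum, and the following trace formulas are well known (see, e.g., \cite{Ko}).

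\begin{lemma}\label{lem:v}
We have $v\ge0$, and
\[
\int v=\frac{\pi m}{2},\qquad\int\lambda v=-\frac{\pi p}{4},\qquad\int\lambda^2v=\frac{\pi H}{8}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:periods}, the polynomial $U_0$ changes sign inside each gap. As it has degree $N$, it has exactly one zero in each gap and no others. Near the left end point of $G_j$, its sign is therefore $(-1)^{N-j+1}$. Hence $v$ first increases and then decreases on $G_j$. It vanishes at both end points, and so $v\ge0$.

Expanding \eqref{eq:cauchy} for $\alpha=0$ and integrating by parts, we obtain
\[
\frac{U_0(\lambda)}{y(\lambda)}=1+\frac1\pi\sum_{k\ge1}\frac{k}{\lambda^{k+1}}\int_\R s^{k-1}v(s)\,ds .
\]
Comparison with \eqref{eq:EU} gives the three integrals.
\end{proof}

\begin{lemma}\label{lem:deficit}
We have $\displaystyle 2m^2-M_2\ge\frac8{3\pi}\int v^3$.
\end{lemma}

\begin{proof}
By \eqref{eq:ZF}, we have $\log Z(\alpha)=m\alpha^2/4-(2m^2-M_2)\alpha^4/64+O(\alpha^6)$. Together with \eqref{eq:logder} and Lemma~\ref{lem:v}, this gives
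\begin{equation}\label{eq:expansion}
\int v-\int\rho_\alpha=\frac{\pi}{16}(2m^2-M_2)\,\alpha^2+O(\alpha^4).
\end{equation}

Equation~\eqref{eq:sie}, with $c=1$, shows that for real $\sigma\in\mathcal V$
\[
B(\rho_\alpha,\sigma)=\int\sigma-\alpha\int\sigma\,\Hil\rho_\alpha .
\]
In particular, $B(v,\sigma)=\int\sigma$. Also $B(\rho_\alpha,\rho_\alpha)=\int\rho_\alpha$, because $\int\rho_\alpha\Hil\rho_\alpha=0$. It follows that
\[
B(v-\rho_\alpha,v-\rho_\alpha)=\int v-\int\rho_\alpha,\qquad B(v-\rho_\alpha,\sigma)=\alpha\int\sigma\,\Hil\rho_\alpha .
\]
We apply the Cauchy--Schwarz inequality for $B$, divide by $\alpha^2$, and let $\alpha\to0$. In view of \eqref{eq:expansion}, this yields
\begin{equation}\label{eq:variational}
\left(\int\sigma\,\Hil v\right)^2\le\frac{\pi}{16}(2m^2-M_2)\,B(\sigma,\sigma).
\end{equation}

It remains to choose $\sigma$. Put $u=\Hil v$, which lies in $W^{1,3/2}(\R)$, and take $\sigma=uv\in\mathcal V$. By \eqref{eq:sie}, we have $u'=1$ on $G$. We use Cotlar's identity
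\[
2\Hil(uv)=u^2-v^2,
\]
which expresses the fact that $(u-iv)^2$, like $u-iv$, is the boundary value of a function in the Hardy space of the upper half plane. Multiplying it by $v$ and integrating gives $-2\int u^2v=\int u^2v-\int v^3$. Hence
\[
\int\sigma\,\Hil v=\int u^2v=\frac13\int v^3 .
\]
Differentiating it gives $\Hil(\sigma')=u-vv'$ on $G$. An integration by parts on each gap then shows that
\[
B(\sigma,\sigma)=\int u^2v-\int uv^2v'=\frac13\int v^3+\frac13\int u'v^3=\frac23\int v^3 .
\]
Inserting these two values into \eqref{eq:variational} proves the lemma.
\end{proof}

\begin{theorem}\label{thm:fourth}
Let $\varphi\in H^1\setminus\{0\}$, and let $\delta$ be as in \eqref{eq:conserved}. Then
\begin{equation}\label{eq:fourth}
M_2\le2m^2(1-\delta),
\end{equation}
with equality for plane waves. Consequently,
\[
M_k\le k!\,m^k(1-\delta)^{k-1},\qquad k\ge1 .
\]
\end{theorem}

\begin{proof}
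By Lemma~\ref{lem:truncation}, it is enough to prove \eqref{eq:fourth} for finite-gap potentials. Put $\widetilde H=H-p^2/m$, $\lambda_0=-p/(2m)$ and $a^2=\widetilde H/m$. Lemma~\ref{lem:v} gives $\int(\lambda-\lambda_0)^2v=\pi\widetilde H/8$. Since $v\ge0$, H\"older's inequality implies
\begin{align*}
\frac{3\pi\widetilde H}{8}=\int\big(a^2-(\lambda-\lambda_0)^2\big)v
&\le\left(\int v^3\right)^{1/3}\left(\int_{-a}^a(a^2-s^2)^{3/2}ds\right)^{2/3}\\
&=\left(\int v^3\right)^{1/3}\left(\frac{3\pi a^4}{8}\right)^{2/3}.
\end{align*}
Hence $\int v^3\ge3\pi m^4/(8\widetilde H)$. Lemma~\ref{lem:deficit} now gives $2m^2-M_2\ge m^4/\widetilde H=2m^2\delta$, which is \eqref{eq:fourth}.

A plane wave has $\delta=\frac12$, and $M_2\ge m^2$ always holds, so there is equality in this case. The bound for $M_k$ follows from \eqref{eq:moments}.
\end{proof}

\section{Time averages}\label{sec:time}

We now pass from the torus measure to single solutions. We call $\varphi\in H^1$ \emph{resonant} if $\sum k_n\omega_n=0$ for some non-zero integer sequence $(k_n)$ with finite support. A non-resonant orbit is equidistributed in its torus. For the fourth moment, a virial identity makes this assumption unnecessary.

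\begin{theorem}\label{thm:time}
Let $\psi$ be the solution of \eqref{eq:nls} with initial value $\varphi\in H^1\setminus\{0\}$.
\begin{enumerate}
\item[(i)] As $T\to\infty$,
\[
\frac1T\int_0^T\mean{|\psi(\cdot,t)|^4}dt=M_2+O(T^{-1}).
\]
In particular, \eqref{eq:main} holds for $k=2$.
\item[(ii)] If $\varphi$ is not resonant, then for every $x$ and every continuous function $h:\C\to\R$,
\[
\lim_{T\to\infty}\frac1T\int_0^Th(\psi(x,t))\,dt=\E\,h(W).
\]
In particular, \eqref{eq:main} holds for all $k\ge1$.
\item[(iii)] The set of resonant initial values is meagre in $H^1$, and it is a null set for every non-degenerate Gaussian measure on $H^1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Consider the one-forms $\beta_\varphi(u)=\Im\mean{\bar\varphi u}$ on $L^2$ and $\beta^0_z(u)=\Im\sum\bar z_nu_n$ on $\ell^2(\Z)$. Their exterior derivatives are the symplectic forms of Proposition~\ref{prop:birkhoff}(i). Hence $\Phi^*\beta^0-\beta$ is closed. By Poincar\'e's lemma, it equals $dS$ for a continuously differentiable function $S:L^2\to\R$.

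Let $\varphi$ be a finite-gap potential. Along the solution we have
\[
\beta_\psi(\psi_t)=-H-\mean{|\psi|^4},\qquad\beta^0_z(z_t)=-\sum_n\omega_nI_n .
\]
Therefore
\[
\frac{d}{dt}S(\psi)=\mean{|\psi|^4}-\Lambda,\qquad\text{where }\Lambda=\sum_n\omega_nI_n-H .
\]
The quantity $\Lambda$ is constant on the torus. The flow preserves the torus measure, so averaging over the torus shows that $\Lambda=M_2$. Thus
\[
\int_0^T\mean{|\psi(\cdot,t)|^4}dt=TM_2+S(\psi(\cdot,T))-S(\varphi).
\]
By Lemma~\ref{lem:truncation} and the continuity of the flow on $H^1$, this identity extends to all $\varphi\in H^1$. The function $S$ is bounded on the compact torus of $\varphi$. This proves the asymptotic formula, and Theorem~\ref{thm:fourth} gives the bound.

(ii) We have $\psi(\cdot,t)=\theta(t)\cdot\varphi$ with $\theta_n(t)=-\omega_nt$. By assumption, each non-trivial character of $\Theta$ has time average zero along $\theta(t)$. Trigonometric polynomials are dense in $C(\Theta)$, so the time average of any continuous function on $\Theta$ is its Haar integral. We apply this to $\theta\mapsto h((\theta\cdot\varphi)(x))$ and use Lemma~\ref{lem:invariance}. Since $\psi$ is bounded, we may also integrate over $x$. Theorem~\ref{thm:fourth} then gives \eqref{eq:main}.

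(iii) Fix a non-zero integer sequence $(k_n)$ with finite support. The function $\sum k_n\omega_n$ is real analytic on $H^1$. By Proposition~\ref{prop:birkhoff}(iii), its derivative with respect to $I_j$ at $I=0$ is $4\sum_nk_n-2k_j$. If this vanished for all $j$, then an index outside the support would give $\sum k_n=0$, and hence all $k_j$ would vanish. Thus the function is not constant. Its zero set is closed and nowhere dense, and it is a null set by Lemma~\ref{lem:null}. There are only countably many such sequences.
\end{proof}

\section{Applications}\label{sec:applications}

The first two subsections return to the setting of the experiments, and there the length $\ell$ is arbitrary. The third concerns rough potentials. In the last one, we show that neither the constant $k!$ nor the non-resonance condition can be improved away.

\subsection{The frequency of rogue waves}

Under the Rayleigh law, the intensity exceeds $r$ times its mean with probability $e^{-r}$. For solutions of \eqref{eq:nls}, the exponential rate is strictly larger.

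\begin{corollary}\label{cor:tails}
Let $\varphi\in H^1\setminus\{0\}$ be non-resonant. For every $x$ and every $r>0$,
\[
\limsup_{T\to\infty}\frac1T\,\big|\{t\in[0,T]\ :\ |\psi(x,t)|^2\ge rm\}\big|\ \le\ \frac{2}{\delta^2}\,e^{-(1+\delta)r}.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:fourth} and $\delta\le\frac12$,
\[
\E\,e^{(1+\delta)|W|^2/m}\le1+\sum_{k\ge1}(1+\delta)^k(1-\delta)^{k-1}=1+\frac{1+\delta}{\delta^2}\le\frac2{\delta^2}.
\]
Now apply Theorem~\ref{thm:time}(ii) to $h(w)=e^{(1+\delta)|w|^2/m}$, and use Markov's inequality.
\end{proof}

\subsection{Partially coherent waves}

Let $\mathsf n$ be a positive Schwartz function on $\R$, the \emph{power spectrum}, and suppose that
\[
\int_\R\mathsf n(q)\,dq=m_0,\qquad\int_\R q\,\mathsf n(q)\,dq=0,\qquad\int_\R q^2\mathsf n(q)\,dq=m_0q_0^2 .
\]
With independent standard complex Gaussian variables $g_q$, put
\[
\varphi(x)=\sum_{q\in(2\pi/\ell)\Z}\left(\frac{2\pi\,\mathsf n(q)}{\ell}\right)^{1/2}g_q\,e^{iqx}.
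\]
At time zero, this field obeys the Rayleigh law exactly. The next result shows that the deviation which develops does not disappear for large $\ell$.

\begin{corollary}\label{cor:coherent}
For each $\ell$, the inequality \eqref{eq:main} for all $k$ and the bound of Corollary~\ref{cor:tails} hold almost surely. As $\ell\to\infty$, we have
\[
\delta\to\frac{m_0}{2q_0^2+4m_0}
\]
in probability. In particular, the long-time kurtosis $M_2/m^2$ is at most
\[
2-\frac{m_0}{q_0^2+2m_0}+o(1).
\]
\end{corollary}

\begin{proof}
The law of $\varphi$ is a non-degenerate Gaussian measure on $H^1$, so that Theorem~\ref{thm:time} gives the first claim.

The quantities $m$, $p$ and $\mean{|\varphi'|^2}$ are sums of independent variables. Their means tend to $m_0$, $0$ and $m_0q_0^2$, and their variances are $O(1/\ell)$. The mean of $\mean{|\varphi|^4}$ tends to $2m_0^2$. If $C$ denotes the covariance function of $\varphi$, then Wick's formula shows that the covariance of $|\varphi(x)|^4$ and $|\varphi(0)|^4$ is $O(|C(x)|^2)$. By Parseval's identity, $\mean{|C|^2}=O(1/\ell)$. Hence the variance of $\mean{|\varphi|^4}$ is also $O(1/\ell)$. Thus $H\to m_0q_0^2+2m_0^2$ in probability, and the limit of $\delta$ follows.
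\end{proof}

In the strongly nonlinear regime $q_0^2\ll m_0$, the bound for the kurtosis approaches $3/2$. In the weakly nonlinear regime, the margin has order $m_0/q_0^2$, which is the order of the correction in Janssen's approximation~\cite{Ja}.

\subsection{A nonlinear Paley--Zygmund theorem}

If the Fourier coefficients of a function in $L^2$ are given independent random phases, the result lies almost surely in every $L^q$ with $q<\infty$. The same is true for Birkhoff coordinates, with the Gaussian constants. From here on, $\ell=1$ again.

\begin{corollary}
Let $\varphi\in L^2\setminus\{0\}$ and $0<c<1$. Then
\[
\int_\Theta\int_\T\exp\left(\frac{c\,|(\theta\cdot\varphi)(x)|^2}{m}\right)dx\,d\theta\le\frac1{1-c}.
\]
In particular, almost every potential with the periodic spectrum of $\varphi$ belongs to $L^q$ for all $q<\infty$.
\end{corollary}

\begin{proof}
Expand the exponential and use \eqref{eq:moments}.
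\end{proof}

\subsection{Small solutions}

Fix $N$, and consider potentials whose non-zero actions are $I_1,\dots,I_N$, each equal to $\varepsilon^2+O(\varepsilon^4)$. By Proposition~\ref{prop:birkhoff}(i), we have
\begin{equation}\label{eq:linear}
\Phi^{-1}(z)(x)=-\sum_{n=1}^Nz_ne^{-2\pi inx}+O(\varepsilon^2),
\end{equation}
uniformly in $x$ and in the arguments of the $z_n$. As $\varepsilon\to0$, the ratio $M_k/m^k$ therefore tends to $N^{-k}\,\E|e^{i\theta_1}+\dots+e^{i\theta_N}|^{2k}$. This tends to $k!$ as $N\to\infty$. Hence the constant $k!$ in Theorem~\ref{thm:leeyang} is optimal for every $k$.

The same potentials produce resonant solutions that violate \eqref{eq:main}.

\begin{proposition}
For every $A>0$, there is a smooth non-zero solution of \eqref{eq:nls} with
\[
\lim_{T\to\infty}\frac1T\int_0^T\mean{|\psi(\cdot,t)|^6}dt>Am^3 .
\]
\end{proposition}

\begin{proof}
Consider the map $(I_1,\dots,I_N)\mapsto(\omega_n-(2\pi n)^2)_{1\le n\le N}$, with all other actions equal to zero. By Proposition~\ref{prop:birkhoff}(iii), its Jacobian at the origin has the eigenvalues $4N-2$, with eigenvector $(1,\dots,1)$, and $-2$. By the inverse function theorem, for small $\varepsilon>0$ there are actions $I_n=\varepsilon^2+O(\varepsilon^4)$ such that
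\[
\omega_n=(2\pi n)^2+(4N-2)\varepsilon^2,\qquad1\le n\le N .
\]
Take $z_n(0)=-\sqrt{I_n}$. By \eqref{eq:linear}, uniformly in $x$ and $t$,
\[
|\psi(x,t)|=\varepsilon\left|\sum_{n=1}^Ne^{2\pi inx+i(2\pi n)^2t}\right|+O(\varepsilon^2).
\]
The time average of $\mean{|\psi|^6}/m^3$ exists, since the solution is quasi-periodic. As $\varepsilon\to0$, it tends to
\[
\frac1{N^3}\int_0^1\!\!\int_0^1\left|\sum_{n=1}^Ne^{2\pi i(nx+n^2t)}\right|^6dx\,dt .
\]
By Bourgain~\cite{Bo}, this is at least a positive constant times $\log N$. We choose $N$ large and then $\varepsilon$ small.
\end{proof}

By H\"older's inequality, these solutions also violate \eqref{eq:main} for any given $k\ge3$, once $A$ is large enough.

\appendix

\section{Zero sets of analytic functions}

The following standard fact was used in the proof of Theorem~\ref{thm:time}. A Gaussian measure, with arbitrary mean, is called non-degenerate if its covariance operator is injective.

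\begin{lemma}\label{lem:null}
Let $f$ be a real analytic function on a real separable Hilbert space, not identically zero. Then $\{f=0\}$ is a null set for every non-degenerate Gaussian measure.
\end{lemma}

\begin{proof}
In an orthonormal eigenbasis $(e_j)$ of the covariance operator, the coordinates are independent and have densities. For any analytic $g$, the set $\{g=0,\ \partial_jg\ne0\}$ meets each line parallel to $e_j$ in a countable set. By Fubini's theorem, it is a null set. We apply this to $f$ and to each of its countably many partial derivatives. It follows that all partial derivatives of $f$ vanish at almost every point of $\{f=0\}$. At such a point, all Fr\'echet derivatives of $f$ would vanish, and $f$ would be identically zero. Hence there is no such point, and $\{f=0\}$ is a null set.
\end{proof}

\end{document}
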